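\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\cl}{cl}

\title{Semihyperbolicity of hyperbolic-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mapping torus of any automorphism of a torsion-free
hyperbolic group is semihyperbolic: its points can be joined,
equivariantly, by uniform quasigeodesics that fellow travel
synchronously. In particular, all free-by-cyclic groups are
semihyperbolic, and all these mapping tori satisfy a quadratic
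isoperimetric inequality.
\end{abstract}

\section*{Introduction}

Our purpose is to prove the theorem below. We deduce it from a sharper
statement about automorphisms of polynomial growth
(Theorem~\ref{technical}), which we prove by an explicit construction.

\begin{thm}\label{main}
Let $\phi$ be an automorphism of a torsion-free hyperbolic group $H$,
for instance a finitely generated free group. Then $G=H\rtimes_\phi\Z$
is semihyperbolic in the sense of Alonso and Bridson \cite{AB}. That is,
given a word metric $d$, there are a constant $K$ and
$(K,K)$-quasigeodesics $\sigma_{xy}$ from $x$ to $y$, for $x,y\in G$,
such that
\begin{enumerate}
\item $\sigma_{gx,gy}=g\sigma_{xy}$ for all $g\in G$, and
\item for all $t\geq0$,
\[
 d\bigl(\sigma_{xy}(t),\sigma_{x'y'}(t)\bigr)
 \leq K\bigl(d(x,x')+d(y,y')+1\bigr).
\]
\end{enumerate}
Here a path stays at its terminal point after reaching it.
\end{thm}

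\begin{rem}[Stronger curvature conditions]
The familiar conditions that imply semihyperbolicity fail already for
free $H$. Free-by-cyclic groups need not be ${\rm CAT}(0)$ \cite{Ger},
and they need not be coarse median, hence need not be hierarchically
hyperbolic \cite{MP}. Examples that are not biautomatic, due to Brady
and Bridson, are reported in \cite{BGGH}.
\end{rem}

For free $H$, Brinkmann \cite{Bri} proved the coarse convexity estimate
\[
 |\phi^i(w)|\leq K\bigl(|w|+|\phi^N(w)|\bigr),\qquad 0\leq i\leq N,
\]
and he took it as a sign that free-by-cyclic groups behave like
${\rm CAT}(0)$ groups even when they are not ${\rm CAT}(0)$.
Theorem~\ref{main} confirms this for the geometry of the whole group.
The closest earlier result is due to Bongiovanni, Ghosh, G\"ultepe, and
Hagen. They call a free-by-cyclic group {\em unbranched} if, roughly
speaking, no three of its maximal product subgroups share a plane.

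\begin{thm}[\cite{BGGH}]
A free-by-cyclic group is hierarchically hyperbolic if and only if it is
unbranched. In particular, unbranched free-by-cyclic groups are
semihyperbolic.
\end{thm}

They note that the semihyperbolic free-by-cyclic groups had not been
classified. Theorem~\ref{main} settles this, and it has the following
consequences.

\begin{cor}\label{dehn}
The group $G$ of Theorem~\ref{main} satisfies a quadratic isoperimetric
inequality. The centralizer of any finite subset of $G$ is finitely
generated, undistorted, and semihyperbolic.
\end{cor}

\begin{cor}\label{infrank}
Every finitely generated group $F\rtimes\Z$, with $F$ free of finite or
infinite rank, is semihyperbolic.
\end{cor}

The quadratic isoperimetric inequality was the original motivation for
\cite{Bri}. For free $H$, it was proved by Macura \cite{Mac} in the case
of polynomial growth and by Bridson and Groves \cite{BG} in general. We
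do not appeal to these theorems. Sun \cite{Sun} proved it for one-ended
torsion-free $H$ and asked whether it holds for all hyperbolic $H$
\cite[Question~1.1]{Sun}. Corollary~\ref{dehn} answers this for
torsion-free $H$, and hence for virtually torsion-free $H$.

Several ingredients come from earlier work. The division of the problem
into a relatively hyperbolic level, a hierarchy of cyclic splittings,
and a bottom level resembling a graph manifold is the one used for free
$H$ in \cite{BGGH}; see also \cite{Mac,AM}. At the bottom level, our
paths are modifications of the special paths that Sisto used in graph
manifolds, and our notion of contraction is a variant of his \cite{Sis}.
The paths that we use inside a plane resemble the automatic structures
on $\Z^2$ described in \cite{NS}. The main new points are a rule for
crossing planes shared by any number of product subgroups, and a lemma
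that removes a logarithmic loss of synchronization.

Section~\ref{basics} collects the results that we quote, states
Theorem~\ref{technical}, and derives the results above from it.
Section~\ref{splittings} puts splittings of mapping tori into two normal
forms. Section~\ref{terms} gives examples and develops the tools for
synchronizing paths. Sections~\ref{twist} and~\ref{cyclic} construct the
paths for the two normal forms, and Section~\ref{final} completes the
proof.

\section{Mapping tori and bicombings}\label{basics}

A {\em mapping torus} will always be a group $G=H\rtimes_\phi\Z$ with
$H$ torsion-free hyperbolic, possibly trivial. The projection
$h\colon G\to\Z$ is the {\em height}. We call $G$ {\em polynomial} if,
for each $a\in H$, the length of a shortest conjugate of $\phi^n(a)$ in
$H$ is bounded by a polynomial in $n$. This length is comparable to
stable length, so it may be measured in any quasiconvex subgroup
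containing the element.

\begin{thm}[{Dahmani--Krishna \cite[Theorems~1.1 and~1.2]{DK}}]\label{DK}
Every mapping torus is hyperbolic relative to a finite, possibly empty,
family of polynomial mapping tori. These are the suspensions of the
maximal polynomially growing subgroups of $H$, which are quasiconvex.
\end{thm}

Groups act on simplicial trees without inversions, and subscripts denote
stabilizers. Suppose that $G$ acts on a tree $T$ with $H\backslash T$
finite and all edge groups $H_e$ trivial or cyclic. Then each vertex
group $H_v$ is quasiconvex in $H$ \cite[Proposition~1.2]{Bow}. Hence
$G_v=H_v\rtimes\Z$ is a mapping torus, and it is polynomial if $G$ is.
We need two standard sources of such actions.

\begin{thm}\label{trees}
Let $G$ be a polynomial mapping torus.
\begin{enumerate}
\item If $H$ is one-ended, then $G$ acts on a tree $T$ such that
$H\backslash T$ is finite, each $H_e$ is cyclic, and each $G_v$ has
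finite image in ${\rm Out}(H_v)$.
\item If $H$ has infinitely many ends, then $G$ acts without a fixed
point on a tree $T$ such that $H\backslash T$ is finite and each $H_e$
is trivial.
\end{enumerate}
\end{thm}

\begin{proof}
In the first case, take the canonical JSJ tree of $H$ \cite{Bow}, or a
point if $H$ is a surface group. The finiteness condition holds at cyclic
and rigid vertices \cite{Lev}. Refine each surface vertex along the
canonical reduction system of the induced mapping class. No piece is
pseudo-Anosov, since growth is polynomial. This is the tree of
\cite[Section~2.4]{DK}. It is canonical, so all of $G$ acts on it.

In the second case, take a maximal proper $\phi$-invariant free factor
system that carries the one-ended free factors. Relative to it, $\phi$ is
irreducible, so it has a train track representative on an $H$-tree with
trivial edge groups (\cite[Section~8]{FM}, or \cite{BH} for free $H$).
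A stretch factor greater than one would give a conjugacy class of
exponential growth. So the representative is an isometry, and it extends
the action to $G$.
\end{proof}

\begin{conv}\label{coarse}
We write $A\lesssim B$ for $A\leq CB+C$, and $A\asymp B$ if also
$B\lesssim A$. The constant $C$, like those in $O(1)$, may depend on the
group and on fixed auxiliary data, but not on the points or paths under
consideration. {\em Close} means at distance $O(1)$. {\em Lipschitz}
means coarsely Lipschitz unless a constant is specified.

A {\em path} is a map $\gamma\colon[0,T]\to X$, not necessarily
continuous, which is extended by a constant after its {\em duration} $T$.
Concatenations may have jumps of size $O(1)$. A path is a
{\em quasigeodesic} if $d(\gamma(s),\gamma(t))\asymp|s-t|$. Two paths are
{\em synchronous} if they are close at all times. The durations of
synchronous quasigeodesics differ by $O(1)$. Such paths remain synchronous
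if we rescale them linearly to new durations that are comparable to the
old ones and differ from each other by $O(1)$.
\end{conv}

Let a torsion-free group $G$ act geometrically, hence freely, on a
geodesic space $X$. A {\em bicombing} is an equivariant family of
quasigeodesics $\sigma(x,y)$ joining the points of a nonempty invariant
subset of $X$, such that paths with close endpoints are synchronous.
Bicombings can be transferred between such spaces, and $G$ is
semihyperbolic exactly when it has one. Some of our constructions involve
a choice of geodesics. The estimates will hold for all choices, so we
obtain equivariance by choosing once for each orbit of pairs $(x,y)$.

\begin{defn}
An element $g\neq1$ is {\em isolated} if the commensurator of
$\langle g\rangle$ in $G$ is cyclic. An orbit $\ell\subset X$ of
$\langle g\rangle$ is {\em contracting} for a bicombing if there are a
Lipschitz retraction $\pi\colon X\to\ell$ and a constant $D$ such that
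${\rm diam}\,\pi(\alpha)\leq D$ whenever $\alpha$ is a subpath of a combing
path that avoids the $D$-neighborhood of $\ell$. A bicombing is
{\em tame} if the orbits of every isolated element are contracting.
The constants may depend on the orbit.
\end{defn}

Here is our main technical result.

\begin{thm}\label{technical}
Every polynomial mapping torus has a tame bicombing.
\end{thm}

To deduce Theorem~\ref{main}, we need an analogue of Rebbechi's theorem
on biautomatic groups \cite{Reb}.

\begin{prop}\label{relhyp}
A finitely generated group that is hyperbolic relative to finitely many
semihyperbolic subgroups is semihyperbolic.
\end{prop}

\begin{proof}
Let $d$ be a word metric for a finite generating set. The relative Cayley
graph has, in addition, an edge for every peripheral element. We use three
facts, in which closeness refers to $d$.
\begin{itemize}
\item Peripheral subgroups are undistorted \cite[Lemma~5.4]{Os}.
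\item Consider two relative quasigeodesics with close endpoints, each using
at most one peripheral edge from any coset. Every vertex of one is close to
a vertex of the other. Every peripheral edge of large $d$-length in one
corresponds to an edge of the other in the same coset, with close endpoints
\cite[Proposition~3.15 and Theorem~3.23]{Os}.
\item The vertices of a relative geodesic are close to any $d$-geodesic
with the same endpoints \cite[Lemma~8.8]{Hr}.
\end{itemize}
Thus $d(u,w)=d(u,v)+d(v,w)+O(1)$ for vertices $u,v,w$ occurring in this
order on a relative quasigeodesic as above.

Choose a relative geodesic $x=g_0,\dots,g_n=y$, and let
$t_i=\max_{k\leq i}d(x,g_k)$. Then $t_k-t_i=d(g_i,g_k)+O(1)$ for
$i\leq k$. During $[t_i,t_{i+1}]$, follow the corresponding edge, or the
linearly rescaled combing path of its coset if the edge is peripheral.

Let $z,z'$ lie on the arcs numbered $i<k$. Then
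$z,g_{i+1},\dots,g_k,z'$ is a relative quasigeodesic as above, so
\[
 d(z,z')=d(z,g_{i+1})+(t_k-t_{i+1})+d(g_k,z')+O(1).
\]
Hence our paths are quasigeodesics. Now compare two of them with close
endpoints. Corresponding long peripheral arcs are synchronous, and they
start at times that differ by $O(1)$. Every other point is close to a
vertex of each path, and a vertex $g$ is reached at time $d(x,g)+O(1)$.
So the paths are synchronous.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and its corollaries]
Theorem~\ref{main} follows from Theorems~\ref{DK} and~\ref{technical} and
Proposition~\ref{relhyp}. The properties in Corollary~\ref{dehn} hold in
every semihyperbolic group \cite{AB}.

Linton \cite[Theorem~1.1]{Lin} showed that a non-free group as in
Corollary~\ref{infrank} is hyperbolic relative to finitely many subgroups
$Q$, each an ascending HNN extension of a finitely generated free group.
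Such a $Q$ has a finite classifying complex of Euler characteristic zero.
If $Q\leq F$, then $Q$ is cyclic. Otherwise $Q=F'\rtimes\Z$ with $F'$ free.
Since $H_2(F';\mathbb Q)=0$ and $\chi(Q)=0$, the finitely generated
$\mathbb Q[t^{\pm1}]$-module $H_1(F';\mathbb Q)$ is torsion. Hence $F'$ has
finite rank, and Theorem~\ref{main} and Proposition~\ref{relhyp} apply.
\end{proof}

\section{More on splittings}\label{splittings}

We say that a mapping torus $G$ is of {\em twist type} if it acts on a
tree $T$ such that $H\backslash T$ is finite, each $H_e$ is trivial or
cyclic, and each $G_v$ has a central element $z_v$ of positive height.
We choose the $z_v$ equivariantly.

Such an element exists if $G_v$ has finite image in ${\rm Out}(H_v)$.
This is clear if $H_v$ is abelian. Otherwise, the centralizer of $H_v$ in
$G_v$ is a nontrivial normal subgroup on which $h$ is injective, so it is
central.

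\begin{lem}\label{standard}
If $G$ is of twist type, then we may choose $T$ to be a point, or to be
bipartite with vertices called {\em planes} and {\em blocks}, such that:
\begin{enumerate}
\item The stabilizer of a plane is the normalizer $N_G(E)=E\rtimes\Z$ of
a maximal cyclic subgroup $E\leq H$. Distinct planes have distinct
subgroups $E$.
\item The stabilizer of an edge joining a plane to a block $c$ contains
$z_c$ and has finite index in the stabilizer of the plane.
\item If $c\neq c'$ are blocks adjacent to one plane, then
$\langle z_c\rangle\cap\langle z_{c'}\rangle=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e$ be an edge with $H_e=1$, so that $G_e=\langle g\rangle$ with
$h(g)>0$. Suppose that $\langle g\rangle\cap\langle z_v\rangle=1$ at an
endpoint $v$. In the quotient graph of groups, subdivide $e$ by a vertex
$u$, give both $u$ and the edge from $u$ to $v$ the group
$\langle g,z_v\rangle\cong\Z^2$, and let $z_u=g$. Do this wherever it
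applies, and then replace the elements $z_v$ by powers of one sufficiently
divisible height. Now the endpoints of any edge with $H_e=1$ have the same
element $z_v$. Collapse all these edges. The common element $z_v$ of a
collapsed subtree is central in its stabilizer.

If any edges remain, we pass to a tree of cylinders, as in \cite{GL}.
For a maximal cyclic subgroup $E\leq H$, the edges with $H_e\leq E$ form a
subtree. Replace each such nonempty subtree by the cone on its vertex set.
The cone points are the planes, and the old vertices are the blocks. The
first property holds because $N_H(E)=E$. If $e$ is an old edge at $c$ with
$H_e\leq E$, then $z_c$ centralizes $H_e$ and so normalizes $E$. This gives
the second property.

In particular, planes have finite valence. After taking further powers, we
may assume that blocks adjacent to one plane have elements $z_c$ that are
equal or have no common power. Fold together the edges at each plane that
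lead to blocks with equal $z_c$. The result is a tree with the same planes,
and $z_c$ is still central in the stabilizer of its block.
\end{proof}

We call a tree as in Lemma~\ref{standard} {\em standard}. If $P,P'$ are
distinct planes adjacent to $c$, then $G_P\cap G_{P'}$ meets $H$ trivially,
so it is a cyclic group containing $z_c$. By the third property, segments of
length five have trivial stabilizer.

\begin{defn}
A $G$-tree is {\em one-sided} if it has one orbit of edges, each $G_e$ is
infinite cyclic with $H_e=1$, and the two ends of each edge are
equivariantly labeled {\em inner} and {\em outer}, subject to the following
condition. No other edge at the outer vertex of $e$ has stabilizer
commensurable with $G_e$.
\end{defn}

In a one-sided tree, the edges whose stabilizers are commensurable with a
given $G_e$ form a subtree. This subtree must be a star, whose {\em center}
is the inner vertex of all its edges. So segments of length three have
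trivial stabilizer.

In both kinds of trees, every loxodromic element is isolated. Indeed, its
commensurator is torsion-free and acts faithfully on its axis.

\begin{prop}\label{dichotomy}
A polynomial mapping torus is of twist type, or it acts without a fixed
point on a one-sided tree.
\end{prop}

\begin{proof}
We use induction on the rank of $H$. If $H$ is trivial, cyclic, or
one-ended, then $G$ is of twist type, in the last case by
Theorem~\ref{trees}. Otherwise, that theorem gives an action on a tree $T$
with all $H_e$ trivial. We may assume that $T$ is minimal and has one orbit
of edges. The groups $H_v$ are proper free factors of $H$, so they have
smaller rank. Hence each vertex group $A=G_v$ acts on a tree $T_A$ that is
standard, or one-sided without a fixed point. We take $T_A$ to be a point
if $A$ is cyclic.

Suppose that an incident edge group $C$ is loxodromic in $T_A$. Then $A$
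is not cyclic, and the commensurator $C'$ of $C$ in $A$ is cyclic. In this
case, we replace $T_A$ by the cone on $A/C'$, with the cone point as outer
vertex. This is a one-sided tree. Thus we may assume that all incident edge
groups are elliptic in the trees $T_A$.

If all the $T_A$ are standard, then refining $T$ by them shows that $G$ is
of twist type. Otherwise, refine $T$ at a single orbit of vertices, using a
one-sided $T_A$. We attach each incident edge $f$ of $T$ at a vertex fixed
by $G_f$. If $G_f$ is commensurable with an edge group of $T_A$, we use the
center of the corresponding star. Then we collapse all edges coming from
$T$, obtaining a tree $T'$.

We claim that $T'$ is one-sided. Suppose that $e'\neq e$ is incident to the
outer vertex of $e$ in $T'$ and that $G_e,G_{e'}$ are commensurable. In the
refined tree, a segment of edges from $T$ joins the outer vertex of $e$ to
$e'$. It is not a point, as $T_A$ is one-sided. Its first edge $f$ is fixed
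by $G_e\cap G_{e'}$, so $G_f$ is commensurable with $G_e$. But then $f$ would
have been attached at the inner vertex of $e$. This proves the claim.

If $A$ has no fixed point in $T_A$, then it has none in $T'$. If $T_A$ is
the cone on $A/C'$, then the noncyclic group $A$ fixes only the image of the
cone point. The edge of $T$ with group $C$ is attached at a leaf of the
cone, and there is a translate of the cone point beyond this edge. The two
cone points have distinct images in $T'$. In both cases, $G$ has no fixed
point.
\end{proof}

\section{Examples and terminology}\label{terms}

\begin{ex}\label{gersten}
Gersten's group \cite{Ger} is the mapping torus of $a\mapsto a$,
$b\mapsto ba$, $c\mapsto ca^2$. It has the presentation
\[
 \langle a,b,c,t\mid [a,t]=1,\ b^{-1}tb=at,\ c^{-1}tc=a^2t\rangle.
\]
It is of twist type. The plane $\langle a,t\rangle$ is adjacent to three
blocks, with central elements $t$, $at$, and $a^2t$. These elements are
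conjugate, but no Euclidean metric gives them equal lengths. They do have
equal heights, so we will use height to measure time in these directions.

The element $(ba^k)^n$ has length $n(k+1)$ in the free group, but it equals
$t^kb^nt^{-k}$. So a path that crosses many blocks cannot simply stay at the
height of its endpoints. Near its endpoints, on the other hand, its height
has to adjust to theirs.
\end{ex}

\begin{ex}
Extend this automorphism by $e\mapsto eb$. This adds the relation
$e^{-1}te=bt$. The element $bt$ is isolated in Gersten's group, and the
Bass--Serre tree of the extension is one-sided, with $\langle bt\rangle$ at
the outer end.
\end{ex}

When an endpoint moves by one unit, the adjustment mentioned in
Example~\ref{gersten} may change the length of our path by a bounded amount
at every dyadic scale. The rest of this section deals with the resulting
logarithmic drift.

\begin{defn}
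A family of points on a quasigeodesic from $x$ to $y$ is {\em sparse} if, for
each $R\geq0$, only $O(1)$ of its members $z$ satisfy
$R\leq d(z,\{x,y\})\leq2R+1$. Two quasigeodesics are {\em almost synchronous}
if they can be cut at sparse families of points into equally many arcs, such
that corresponding arcs are synchronous when each is started at time zero.
\end{defn}

\begin{lem}[Synchronization]\label{sync}
There is an isometry-invariant rule for reparametrizing quasigeodesics
under which they remain quasigeodesics, and almost synchronous ones become
synchronous.
\end{lem}

\begin{proof}
Let $\gamma\colon[0,T]\to X$ be a $(\lambda,\lambda)$-quasigeodesic from $x$
to $y$, where $\lambda$ is the same for all paths considered. Let
$\epsilon=1/(2\lambda)$, and define
\begin{align*}
 A(t)&=1+\sup_{s\leq t}\bigl(d(x,\gamma(s))+\epsilon(t-s)\bigr),\\
 B(t)&=1+\sup_{t\leq s\leq T}\bigl(d(y,\gamma(s))+\epsilon(s-t)\bigr),\\
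 \tau(t)&=\bigl(1+d(x,y)\bigr)\frac{A(t)}{A(t)+B(t)}.
\end{align*}
We have $A(t)\asymp t$ and $B(t)\asymp T-t$. For $s<t$, both $A(t)-A(s)$ and
$B(s)-B(t)$ lie between $\epsilon(t-s)$ and $C(t-s)+C$. The identity
\[
 A(t)B(s)-A(s)B(t)=B(s)\bigl(A(t)-A(s)\bigr)+A(s)\bigl(B(s)-B(t)\bigr)
\]
shows that $\tau$ is increasing and $\tau(t)-\tau(s)\asymp t-s$. We use $\tau$
as the new parameter, which amounts to composing $\gamma$ with a coarse
inverse of $\tau$.

Let $\gamma'$ be almost synchronous with $\gamma$. Matching corresponding arcs
gives a monotone correspondence $t\mapsto t'$ such that $\gamma(t)$ is close to
$\gamma'(t')$. Each cut contributes a bounded error in time, so sparseness
gives, for $s\leq t$,
\[
 |(t'-s')-(t-s)|\lesssim\log\frac{1+t}{1+s}+\log\frac{1+T}{1+T-t}.
\]
In the supremum defining $A(t)$, a term can exceed the term $s=t$ only if
$s\geq t/(2\lambda^2)-2$. For such $s$, the first logarithm is bounded. The same
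reasoning applies with the paths interchanged, and to $B$. Hence
\[
 |A(t)-A'(t')|\lesssim\log\frac{1+T}{1+T-t},\qquad
 |B(t)-B'(t')|\lesssim\log\frac{1+T}{1+t}.
\]
We conclude that
\[
 |\tau(t)-\tau'(t')|\lesssim
 \frac{B(t)\,|A(t)-A'(t')|+A(t)\,|B(t)-B'(t')|}{1+T}=O(1),
\]
because $u\log(1/u)$ is bounded on $(0,1]$.
\end{proof}

\begin{lem}\label{doubling}
Fix $k$. Suppose that a quasigeodesic passes through points $q_j$ at times $t_j$,
where $t_{j+1}\geq t_j+1$. Let $D_j\geq1$ be a nondecreasing sequence with
$D_{j-k}\lesssim t_j\lesssim D_{j+k}$ whenever these terms are all defined. Then
the points $q_j$ for which $D_{j+k}\geq2D_{j-k}$, together with their neighbors
$q_{j\pm1}$, form a sparse family.
\end{lem}

\begin{proof}
It suffices to bound the number of such $j$ with $t_j\in[s,2s+1]$. Discard the
first and last $2k$ indices in this time interval. For the remaining ones,
$s\lesssim D_{j-k}\leq D_{j+k}\lesssim s$. A nondecreasing sequence in this range,
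bounded below by one, can double only $O(1)$ times.
\end{proof}

We write $s\pm r$ for the interval $[s-r,s+r]$, and $\cl(t;I)$ for the point of an
interval $I$ closest to $t$. This is the median of $t$ and the endpoints of $I$.
It lies between $t$ and any point of $I$.

\begin{defn}[Substitution]\label{subst}
Consider a path from $x$ to $y$ with disjoint marked quasigeodesic arcs. Suppose
that each marked arc comes with a {\em substitute}, a quasigeodesic whose
endpoints are close to its own. Let $T_0,T_1\geq1$ be the durations of the arc and
its substitute, and let $r$ be the distance from $\{x,y\}$ to the set of endpoints
of the arc. We replace the arc by its substitute, rescaled linearly to the duration
\[
 T_*=\cl(T_0;\,T_1\pm r).
\]
\end{defn}

\begin{rem}\label{substrem}
The duration $T_*$ lies between $T_0$ and $T_1$ and is Lipschitz in $T_0,T_1,r$. We
will use two further observations.
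\begin{enumerate}
\item If $r=O(1)$ or $T_0=T_1+O(1)$, then $T_*=T_1+O(1)$.
\item We have $T_*=T_0$ unless $r\lesssim T_0$. If the resulting path is a
quasigeodesic, then the endpoints of these exceptional arcs are sparse. Indeed,
the exceptional arcs with an endpoint at distance about $R$ from $\{x,y\}$ are
disjoint and have duration $\gtrsim R$.
\end{enumerate}
Suppose that two such paths, with close endpoints, contain stretches that are
synchronous before substitution. Suppose also that their marked arcs correspond,
apart from arcs of bounded duration, with close endpoints and synchronous
substitutes. If we cut at the ends of the arcs that are exceptional in either path,
then corresponding parts are synchronous after substitution. So substitution costs
only a sparse family of cuts.
\end{rem}

\section{Automorphisms of twist type}\label{twist}

\begin{prop}\label{twistprop}
A mapping torus of twist type has a tame bicombing.
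\end{prop}

Fix a standard tree. If it is a point, then $G$ has a central element $z$ of positive
height, and $G$ acts geometrically on $Y\times\R$, where $Y$ is a Cayley graph of the
hyperbolic group $G/\langle z\rangle$. Products of linearly parametrized geodesics give
a bicombing. It is tame, since $G$ is cyclic or has no isolated elements. From now on,
the tree is not a point.

\medskip\noindent{\bf The model space.}
For each plane of the tree, take a Euclidean plane $P$ on which its stabilizer acts
geometrically, with an equivariant affine height function $h$. After squaring the
elements $z_c$, we may assume that they act on adjacent planes by translations. The lines
in $P$ parallel to $z_c$ are the {\em $c$-lines}. They are parametrized by a line
$\Lambda_{c,P}$.

For a block $c$, the group $G_c/\langle z_c\rangle$ contains $H_c$ with finite index, so it
is hyperbolic. Attach the lines $\Lambda_{c,P}$ to its Cayley graph by finitely many orbits
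of edges of length one. We obtain a hyperbolic space $Y_c$ with a geometric action. The lines
are periodic, with pairwise incommensurable stabilizers, and they fall into finitely many
orbits. So the nearest point projection of one line to another has diameter $O(1)$.

Let $X_c=Y_c\times\R$, with the $\ell^1$ metric, where $G_c$ acts on $\R$ through $h$. Write
$\bar u\in Y_c$ for the projection of $u\in X_c$, and write $\ell_\eta=\{\eta\}\times\R$.
Identify $\Lambda_{c,P}\times\R$ with $P$, and glue the $X_c$ along the planes. The resulting
geodesic space $X$ carries a geometric action of $G$ and a $1$-Lipschitz height function $h$.
Distinct planes are at distance at least one. We write $\ell(t)$ for the point of height $t$
on a line $\ell$.

Each $X_c$ is undistorted, since there is a Lipschitz retraction $X\to X_c$. To see this, let
$c'$ be another block adjacent to a plane $P\subset X_c$. Send everything beyond a plane
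$P'\neq P$ of $X_{c'}$ to the points of equal height on one $c'$-line of $P'$. Then project
$Y_{c'}$ to $\Lambda_{c',P}$, preserving heights. The composition is Lipschitz because
$\Lambda_{c',P'}$ has bounded projection.

Since $\Lambda_{c,P}$ is a periodic line in a hyperbolic space, there is a seminorm $|\cdot|_c$
on the vectors of $P$, vanishing exactly in the direction of $z_c$, such that
\[
 d_{Y_c}(\bar u,\bar v)=|u-v|_c+O(1)\qquad(u,v\in P).
\]

We will join points of the union of the planes. Let $x\in P_0$ and $y\in P_m$, and let
$P_0,c_1,P_1,\dots,c_m,P_m$ be the geodesic in the tree. In $Y_{c_j}$, project the lines of
$P_{j-1}$ and $P_j$ to one another. Let $\eta_j^-$ and $\eta_j^+$ be the midpoints of the
intervals spanned by the projections, on the lines of $P_{j-1}$ and $P_j$ respectively. The
$j$-th {\em bridge} is a geodesic from $\eta_j^-$ to $\eta_j^+$, and $w_j\geq1$ is its length.
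If we extend the bridge along the two lines, then distances along the extended path are
additive up to $O(1)$, by hyperbolicity.

Let $\ell_j^\pm=\ell_{\eta_j^\pm}$. For $0<j<m$, the lines $\ell_j^+$ and $\ell_{j+1}^-$ cross
at a point $n_j\in P_j$. Let $p_j=h(n_j)$, and let $p_m=h(y)$.

\begin{lem}\label{distance}
For $i<k$, we have
\[
 \sum_{i<j\leq k}w_j+\sum_{i<j<k-1}|p_{j+1}-p_j|\lesssim d(P_i,P_k).
\]
There is a constant $C_0\geq1$ such that, for $0<j<m$,
\[
 d(x,n_j)\leq C_0\min\{d(x,\ell_{j+1}^-),\,d(x,P_{j+1})\},\qquad
 d(y,n_j)\leq C_0\,d(y,P_{j-1}).
\]
\end{lem}

\begin{proof}
Let $u_j\in P_j$. Since blocks are undistorted,
\begin{equation}\label{bridge}
 d(u_{j-1},\ell_j^-)+w_j+d(\ell_j^+,u_j)\lesssim d(u_{j-1},u_j).
\end{equation}
Planes are undistorted as well, and only finitely many angles occur between the lines, so
$d(u_j,n_j)\lesssim d(u_j,\ell_j^+)+d(u_j,\ell_{j+1}^-)$. Each assertion follows by choosing
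the $u_j$ in order along a geodesic that realizes the distance on its right hand side. The
additive constants are absorbed because $d(u_{j-1},u_j)\geq1$.
\end{proof}

\medskip\noindent{\bf Paths in a plane.}
Choose $\kappa>0$ such that $|w|_c\geq\kappa|h(w)|$ whenever $c\neq c'$ are adjacent to a plane
and $w$ is a vector parallel to $z_{c'}$. Let $K=2C_0$. Choose $M\geq K$ so large that
$M\kappa\geq K+2$ and that, in each plane, the finitely many cones
\[
 \{w:|h(w)|\geq M|w|_c\}
\]
meet pairwise only at zero. For a $c$-line $\ell\subset P$ and $v\in P$, let
\[
 S(\ell,v)=h(v)\pm M|v-u|_c,\qquad\text{where }u\in\ell.
\]

We define a path $\sigma_P(u,v)$ as follows. If $v-u$ lies in none of the cones, it is the
straight segment. If $v-u$ lies in the cone of $c$, it follows the $c$-line $\ell$ through $u$ to
the height $\cl(h(u);S(\ell,v))$, and then it goes straight to $v$. We parametrize by arc length
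in the norm $\max\{|h|,\epsilon\|\cdot\|\}$, with $\epsilon>0$ so small that this norm equals $|h|$
on all the cones. The corner is a continuous piecewise linear function of $(u,v)$, so $\sigma_P$
is a bicombing. It has the following property for {\em every} adjacent block $c$.

\begin{itemize}
\item[$(*)$] Let $\ell$ be the $c$-line through $u$, and let $u_1\in\ell$ have height
$\cl(h(u);S(\ell,v))$. Then $\sigma_P(u,v)$ follows $\ell$ to $u_1$, changing height at unit speed,
and continues as $\sigma_P(u_1,v)$. The latter path crosses the $c$-lines monotonically, at a
speed bounded away from zero.
\end{itemize}
Indeed, if $v-u$ lies in the cone of another block, then $u_1=u$, and both segments point into the
same half of that cone.

\medskip\noindent{\bf Paths in $X$.}
We have to choose heights along the bridges. Let
\begin{align*}
 \beta_j&=\cl\bigl(p_j;\ h(y)\pm K\,d(y,P_j)\bigr)&&(1\leq j\leq m),\\
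 y_j&=\ell_{j+1}^-(\beta_{j+1})&&(1\leq j<m),
\end{align*}
and let $y_m=y$. Thus $y_j\in P_j$. For $\eta\in Y_{c_j}$, define
\begin{align*}
 a_j(\eta)&=\cl\bigl(\beta_j;\ h(x)\pm K\,d(x,\ell_\eta)\bigr),\\
 I_j(\eta)&=h(y_j)\pm M\bigl(d_{Y_{c_j}}(\eta,\bar y_j)+C_1\bigr),\\
 b_j(\eta)&=\cl\bigl(a_j(\eta);\,I_j(\eta)\bigr).
\end{align*}
Here $C_1\geq0$ is a constant such that $d_{Y_{c_j}}(\eta,\bar y_j)+C_1\geq|y_j-n_j|_{c_j}$
whenever $j<m$ and $\eta$ lies on the bridge. The function $a_j$ is $K$-Lipschitz, and $b_j$ is
$M$-Lipschitz. Let
\[
 q_j=\ell_j^-\bigl(b_j(\eta_j^-)\bigr),\qquad r_j=\ell_j^+\bigl(b_j(\eta_j^+)\bigr),\qquad q_{m+1}=y.
\]
Our path is $\gamma(x,y)=\Gamma_0\Gamma_1\cdots\Gamma_m$, where $\Gamma_0=\sigma_{P_0}(x,q_1)$.
For $j\geq1$, the path $\Gamma_j$ follows the graph of $b_j$ over the bridge from $q_j$ to $r_j$,
moving at speed $1/M$ in $Y_{c_j}$, and then it follows $\sigma_{P_j}(r_j,q_{j+1})$.

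We make one modification. Fix a large radius. For each line $\Lambda_{c_j,P}$, consider the arc of
the bridge between its first and last visits to the neighborhood of the line of that radius. Two
such {\em overlaps} have bounded intersection. Discard the short ones, and shorten the others by a
constant to make them disjoint. We mark the parts of the graph of $b_j$ over these arcs, and we
substitute paths of $\sigma_P$ for them as in Definition~\ref{subst}. The ends of a long overlap are
close to the projections of the ends of the bridge to the line. So the long overlaps of bridges with
close endpoints correspond, as required in Remark~\ref{substrem}.

\begin{lem}\label{heights}
The following statements hold.
\begin{enumerate}
\item On the $j$-th bridge, $b_j$ lies between $a_j$ and $\beta_j$.
\item For $1<j<m$, the height of $q_j$ lies in the convex hull of $p_{j-1},p_j,p_{j+1}$.
\item For $1\leq j\leq m$, we have
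$h(r_j)=\cl\bigl(a_j(\eta_j^+);\,S(\ell_j^+,q_{j+1})\bigr)+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j<m$, the interval $h(y)\pm K\,d(y,P_j)$ contains $\beta_{j+1}$, and it contains $p_{j+1}$ by
Lemma~\ref{distance}. So $\beta_j$ lies between $p_j$ and $\beta_{j+1}$, and also between $p_j$ and
$p_{j+1}$. In particular,
\[
 |\beta_j-h(y_j)|\leq|p_j-\beta_{j+1}|\leq M|y_j-n_j|_{c_j}.
\]
Thus $\beta_j\in I_j(\eta)$ along the bridge. This also holds for $j=m$, since $\beta_m=h(y)$, and
the first statement follows.

For $j>1$, Lemma~\ref{distance} gives $p_{j-1}\in h(x)\pm K\,d(x,\ell_j^-)$. Hence the sequence
\begin{equation}\label{order}
 p_{j-1},\quad a_j(\eta_j^-),\quad h(q_j),\quad\beta_j
\end{equation}
is monotone, which gives the second statement.

The endpoints of $I_j(\eta_j^+)$ are close to those of $S(\ell_j^+,y_j)$. This proves the third
statement if $q_{j+1}=y_j$. Otherwise, $j<m$ and $a_{j+1}(\eta_{j+1}^-)\neq\beta_{j+1}$. Let
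$\rho=d(x,\ell_{j+1}^-)$. Then $a_{j+1}(\eta_{j+1}^-)$ differs from $h(x)$ by exactly
$K\rho=2C_0\rho$, while $|p_j-h(x)|\leq C_0\rho$. By \eqref{order}, both $t=h(q_{j+1})$ and
$t=h(y_j)$ satisfy $|t-p_j|\geq C_0\rho$. For these two values,
\[
 S\bigl(\ell_j^+,\ell_{j+1}^-(t)\bigr)\supset t\pm(K+2)|t-p_j|\supset p_j\pm(K+1)C_0\rho.
\]
On the other hand,
\[
 |a_j(\eta_j^+)-p_j|\leq K\,d(x,n_j)+|h(x)-p_j|\leq(K+1)C_0\rho.
\]
So $a_j(\eta_j^+)$ lies in both $S(\ell_j^+,y_j)$ and $S(\ell_j^+,q_{j+1})$, and the third statement
follows again.
\end{proof}

The third statement is the point of the construction. It says that $r_j$ is the correct place to
leave $\ell_j^+$ on the way to $q_{j+1}$, although $r_j$ was defined without reference to $q_{j+1}$.
A recursive definition would multiply the Lipschitz constants at every plane.

\begin{lem}\label{qg}
The paths $\gamma(x,y)$ are quasigeodesics.
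\end{lem}

\begin{proof}
The paths are Lipschitz, so we need to bound elapsed time by distance.

Let $j\geq1$. By Lemma~\ref{heights}(3) and $(*)$, the path $\sigma_{P_j}(r_j,q_{j+1})$ crosses the
$c_j$-lines at a definite speed after time $O(1)$. The same holds for the substitutes, because $b_j$
is $M$-Lipschitz. So $\Gamma_j$ projects to a quasigeodesic in $Y_{c_j}$ that follows the bridge and
then the line of $P_j$. This has two consequences.
\begin{itemize}
\item[(a)] For $z\in\Gamma_j$, the time from $q_j$ to $z$ is $\lesssim d(z,P_{j-1})$.
\item[(b)] For $j<m$, the duration of $\Gamma_j$ is $\lesssim w_j+|h(q_{j+1})-p_j|$.
\end{itemize}
In particular, each $\Gamma_j$ is a quasigeodesic, and so is $\Gamma_0$.

Let $z\in\Gamma_i$ and $z'\in\Gamma_k$, with $i<k$, and let $L=d(z,z')$. Every geodesic from $z$ to $z'$
meets $P_i,\dots,P_{k-1}$. By (a), the time from $q_k$ to $z'$ is $\lesssim L$, and so
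$d(z,q_k)\lesssim L$. Repeating this argument three times, we bound the durations of those of
$\Gamma_{k-1},\Gamma_{k-2},\Gamma_{k-3}$ whose index exceeds $i$. By (b) and Lemmas~\ref{heights}(2)
and~\ref{distance}, the total duration of the $\Gamma_j$ with $i<j\leq k-4$ is
$\lesssim d(P_i,P_{k-1})\leq L$. It follows that $d(z,q_{i+1})\lesssim L$, which bounds the time
spent in $\Gamma_i$.
\end{proof}

\begin{lem}\label{moves}
Suppose that $x$ or $y$ is moved a bounded distance, within its plane or to another plane of a
common block. Then the old and new paths are almost synchronous.
\end{lem}

\begin{proof}
We first match up the pieces. There are four cases.

{\em Case 1: The endpoint stays in its plane.} All the data in the construction change by $O(1)$,
so corresponding pieces are synchronous before substitution.

{\em Case 2: The point $y$ moves to $y'$ across a new block $c_{m+1}$.} By \eqref{bridge}, the new
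bridge is bounded, and the lines $\ell_{m+1}^\pm$ pass close to $y$. Hence $b_{m+1}=h(y)+O(1)$ on that
bridge, and $\Gamma_{m+1}$ is bounded. The new $\beta_m$ is close to $h(y)$ because $d(y',P_m)=O(1)$,
and the new $y_m$ is close to $y$. So the other pieces match as in Case~1.

{\em Case 3: The point $x$ moves to $x'$ across a new block.} Call this block $c_0$, and keep the other
indices. The data for $c_1,\dots,c_m$ change by $O(1)$. The new bridge is bounded, the lines
$\ell_0^\pm$ pass close to $x$, and $a_0=h(x)+O(1)$ on the bridge. Up to bounded error, the new path
therefore follows the $c_0$-line through $x$ to $r_0$, changing height at unit speed, and continues as
$\sigma_{P_0}(r_0,q_1)$. By Lemma~\ref{heights}(3) and $(*)$, this is synchronous with
$\sigma_{P_0}(x,q_1)$.

{\em Case 4: The plane $P_0$ or $P_m$ changes, but the blocks do not.} Suppose first that $y$ moves.
The point $\eta_m^-$ changes by $O(1)$, since it is close to the projection of $\bar y$. So only
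$\Gamma_m$ needs attention. Extend the last bridge along the line of $P_m$ to $\bar y$, at the same
average speed in $Y_{c_m}$. We have $b_m(\bar y)=h(y)+O(1)$. By Remark~\ref{substrem}(1), the final arc
$\sigma_{P_m}(r_m,y)$ is synchronous with the rescaled substitute for the overlap with this line. Thus,
up to bounded error, $\Gamma_m$ is the graph of $b_m$ over the extended bridge, with all long overlaps
substituted. This description does not single out $P_m$. The old and new extended bridges are
synchronous by hyperbolicity, and $b_m$ changes by $O(1)$, so Remark~\ref{substrem} applies.

Now suppose that $x$ moves. Then $\eta_1^+$ changes by $O(1)$, and only the part of the path before
$r_1$ needs attention. Extend the first bridge backward to $\bar x$. We claim that, up to bounded error,
this part follows $\ell_{\bar x}$ at unit speed to the height $b_1(\bar x)$, and then follows the graph
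of $b_1$ over the extended bridge, with all long overlaps substituted. The claim finishes this case
as before.

Note that $a_1(\bar x)=h(x)$. If $b_1(\bar x)=h(x)$, then the claim follows from
Remark~\ref{substrem}(1) with $r=O(1)$. Otherwise, say $h(x)$ lies above $I_1(\bar x)$. Along the
extended bridge, the top of $I_1$ decreases at rate $M$, up to $O(1)$, while $a_1$ decreases at rate at
most $K\leq M$. So $b_1$ stays close to the top of $I_1$, and
\[
 b_1(\bar x)=h(q_1)+M|q_1-x|_{c_1}+O(1).
\]
Up to bounded error, $\sigma_{P_0}(x,q_1)$ follows $\ell_{\bar x}$ to this height and then takes time
$M|q_1-x|_{c_1}$ to reach $q_1$. This is also the time that the graph spends over the overlap. So
$T_0=T_1+O(1)$, and Remark~\ref{substrem}(1) proves the claim.

These four cases and their inverses cover all moves. It remains to show that we need to cut at only a
sparse family of the points $q_j$. Call an index $0<j<m$ {\em quiet} if
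\[
 |p_j-h(y)|\leq K\,d(y,P_j)\qquad\text{and}\qquad|p_j-h(x)|\leq K\,d(x,P_{j-1}).
\]
In this case $\beta_j=p_j$, and $a_j=b_j=p_j$ along the bridge. Suppose that $j$ and $j+1$ are quiet for
both paths, and that the planes $P_{j-1},\dots,P_{j+2}$ are common to both. Then, before substitution,
the two versions of $\Gamma_j$ have exactly the same duration. We need not cut between consecutive
pieces of this kind.

If $j$ is not quiet, then Lemma~\ref{distance} and $K=2C_0$ give
\[
 d(y,P_{j-1})>2\,d(y,P_j)\qquad\text{or}\qquad d(x,P_{j+1})>2\,d(x,P_{j-1}).
\]
For $2\leq j\leq m-2$, Lemmas~\ref{distance} and~\ref{heights}(2) also give
\begin{align*}
 d(x,P_{j-1})&\leq d(x,q_j)\lesssim d(x,P_{j+2}),\\
 d(y,P_{j-1})&\leq d(y,q_j)\lesssim d(y,P_{j-2}).
\end{align*}
We apply Lemma~\ref{doubling}, with $k=2$, to each path and its reverse. It shows that the required cuts
are sparse. By Remark~\ref{substrem}, so are the cuts due to substitution.
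\end{proof}

\begin{proof}[Proof of Proposition~\ref{twistprop}]
Close points of the union of the planes are related by boundedly many moves as in Lemma~\ref{moves}.
Hence Lemmas~\ref{qg}, \ref{moves}, and~\ref{sync} yield a bicombing.

A nontrivial element that is elliptic in the tree is commensurated by a copy of $\Z^2$. So an isolated
element $g$ is loxodromic. Map $X$ to the tree, project to the axis of $g$, and identify the axis
coarsely with an orbit $\ell$ of $\langle g\rangle$. This gives a Lipschitz retraction
$\pi\colon X\to\ell$. A subpath of $\gamma(x,y)$ with large $\pi$-image contains a point $q_j$ such that
$P_{j-2},\dots,P_{j+2}$ lie on the axis. By Lemma~\ref{heights}(2), $q_j$ lies in a compact set that
depends only on these planes. By periodicity, $q_j$ is close to $\ell$. So $\ell$ is contracting.
\end{proof}

\section{Splittings over cyclic groups}\label{cyclic}

\begin{prop}\label{cyclicprop}
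Let a mapping torus $G$ act on a one-sided tree. If all vertex groups have tame bicombings, then so
does $G$.
\end{prop}

We begin with the basic properties of contraction.

\begin{lem}\label{contract}
Let $A$ be a torsion-free group with a bicombing of its Cayley graph. Let $g\in A$ be isolated and
undistorted, and suppose that $\ell=\langle g\rangle$ is contracting, with retraction $\pi$ and
constant $D$.
\begin{enumerate}
\item Let $\alpha$ be a subpath of a combing path, from $u$ to $v$, that meets the $D$-neighborhood of
$\ell$. Between its first and last visits, $\alpha$ is Hausdorff close to the segment of $\ell$ from
$\pi(u)$ to $\pi(v)$. Before the first visit, $\pi$ is close to $\pi(u)$ on $\alpha$, and after the last
visit, it is close to $\pi(v)$.
\item We may take $\pi$ to be $\langle g\rangle$-equivariant.
\item Fix $k\neq1$. The sets $\pi(a\langle k\rangle)$ have uniformly bounded diameter, as $a$ ranges over
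the elements for which $a\langle k\rangle a^{-1}$ is not commensurable with $\langle g\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
Arcs outside the neighborhood have bounded projection. So an arc that leaves it and returns has close
endpoints, and hence bounded duration. This gives the first statement. In particular, for any $u\in\ell$,
the point $\pi(v)$ is close to the last visit of $\sigma(u,v)$. Thus $\pi$ is equivariant up to uniformly
bounded error, and we can make it exactly equivariant after enlarging $D$.

The element $k'=aka^{-1}$ moves all points $u,v\in a\langle k\rangle$ a bounded distance. By equivariance,
it moves all points of $\sigma(u,v)$ a bounded distance. If $\pi(u)$ and $\pi(v)$ are far apart, then it
moves a long segment of $\ell$ a bounded distance. Since balls are finite, $g^{-i}k'g^i=g^{-j}k'g^j$ for some
$i\neq j$. So $k'$ lies in the cyclic commensurator of $\langle g\rangle$, contrary to assumption.
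\end{proof}

\begin{proof}[Proof of Proposition~\ref{cyclicprop}]
Let $X$ be the usual tree of Cayley graphs $X_v$. For each edge $e$, an orbit of $G_e$ in one adjacent
vertex space is joined, point by point, to an orbit in the other. We write $\ell_e$ for both of these
close copies. The height extends to an equivariant Lipschitz function on $X$, and we let $\ell_e(t)$ be the
highest point of $\ell_e$ of height at most $t$. Sending each point $z$ beyond $e$ to $\ell_e(h(z))$ defines
a Lipschitz retraction onto $X_v$. So vertex spaces are undistorted.

If $v$ is the outer vertex of $e$, then $G_e$ is its own commensurator in $G_v$. By tameness, we have
retractions $\pi_e\colon X_v\to\ell_e$, which we choose equivariantly. For every other edge $f$ at $v$, the
set $\pi_e(\ell_f)$ has diameter $O(1)$, by Lemma~\ref{contract}(3). We extend $\pi_e$ beyond $f$ by a
constant value in this set, again equivariantly. On the inner side of $e$, we let $\pi_e(z)=\ell_e(h(z))$.
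Now the maps $\pi_e\colon X\to\ell_e$ are uniformly Lipschitz.

\medskip\noindent{\bf The paths.}
Let $x\in X_{v_0}$ and $y\in X_{v_n}$, and let $v_0,e_1,v_1,\dots,e_n,v_n$ be the geodesic in the tree.
Write $\ell_i=\ell_{e_i}$. One of $x,y$ lies on the outer side of $e_i$, and we let $q_i$ be its image
under $\pi_{e_i}$. Call the other one $o_i$. On the outer copy of $\ell_i$, let
\[
 \hat q_i=\ell_i\Bigl(\cl\bigl(h(q_i);\ h(o_i)\pm K\,d(o_i,\ell_i)\bigr)\Bigr),
\]
where $K$ is a large constant. Let $q_0=x$ and $q_{n+1}=y$. For $1<i<n$, the point $q_i$ depends only on
$e_{i-1},e_i,e_{i+1}$.

The $i$-th {\em piece} of our path lies in $X_{v_i}$. Start with the endpoints $q_i,q_{i+1}$. For
$j=i,i+1$, replace $q_j$ by $\hat q_j$ if $v_i$ is the outer vertex of $e_j$. Take the combing path between
the resulting points. If we replaced $q_i$, delete the part before the last visit to the $D$-neighborhood of
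$\ell_i$. If we replaced $q_{i+1}$, delete the part after the first visit to the $D$-neighborhood of
$\ell_{i+1}$. By Lemma~\ref{contract}, the endpoints of the remaining path are close to $q_i$ and $q_{i+1}$.
If the deleted parts overlap, then these points are close, and we use a constant piece. We concatenate the
pieces, pausing for one unit of time at each edge.

For each edge $f\neq e_i,e_{i+1}$ with outer vertex $v_i$, consider the arc of the $i$-th piece between its
first and last visits to the $D$-neighborhood of $\ell_f$. These arcs have bounded intersections. As before,
we discard the short ones and shorten the others to make them disjoint. For each of them, we substitute the
combing path in the {\em inner} vertex space of $f$ between the corresponding points of $\ell_f$. We call the
substitutes {\em excursions}.

\medskip\noindent{\bf The paths are quasigeodesics.}
First consider the path before substitution. Let $z,z'$ lie in the pieces numbered $i<k$. A geodesic from
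$u_i=z$ to $u_{k+1}=z'$ meets the lines $\ell_j$, $i<j\leq k$, in order, at points $u_j$. Of the two points
$u_{j\pm1}$, the one on the outer side of $e_j$ projects close to $q_j$, by Lemma~\ref{contract}. Hence
\begin{equation}\label{cross}
 d(u_j,q_j)\lesssim d(u_{j-1},u_j)+d(u_j,u_{j+1}).
\end{equation}
Since $k-i\leq d(z,z')$, summation shows that the time from $z$ to $z'$ is $\lesssim d(z,z')$.

Now let $z$ lie in an excursion across $f$ that ends at $q$, and let $z'$ come after this excursion. By
Lemma~\ref{contract} and the way we extended $\pi_f$, the point $\pi_f(z')$ is close to $q$. A geodesic from
$z$ to $z'$ meets $\ell_f$ at a point $u$, and $d(u,q)\lesssim d(u,z')$. So $d(z,q)\lesssim d(z,z')$, and we
may replace $z$ by $q$. We treat $z'$ in the same way. Substitution changes durations by bounded factors,
so the previous estimate applies.

\medskip\noindent{\bf The paths are almost synchronous.}
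The hypotheses and the construction are symmetric under reversal of all paths. So it suffices to move $x$
to an adjacent vertex $x'$. By Lemma~\ref{contract}(1), the points at which we cut and the ends of long marked
arcs are close to projections of the endpoints of a combing path. They move by $O(1)$ when those endpoints do.

If $x'\in X_{v_0}$, then all $q_i$ and $\hat q_i$ move by $O(1)$, and corresponding pieces are synchronous.
Otherwise, we may assume that $x\in\ell_1$ and $x'\in X_{v_1}$. The same reasoning applies to the pieces with
$i\geq2$. If $v_0$ is the outer vertex of $e_1$, then $q_1=x$. So the piece in $X_{v_0}$ is bounded, and the
pieces in $X_{v_1}$ are synchronous.

If $v_0$ is the inner vertex, then $\hat q_1$ is close to $x'$. The first piece for $x'$ therefore consists of
an arc along $\ell_1$ to $q_1$, followed by a path synchronous with the piece for $x$ in $X_{v_1}$. Unless this
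arc is bounded, it is replaced by an excursion. By Remark~\ref{substrem}(1), the excursion is synchronous with
the combing path from $x$ to $q_1$ in $X_{v_0}$. That is the first piece for $x$. It has no long marked arcs,
because its endpoints lie on $\ell_1$, which has bounded projections.

We now count cuts. For $i\geq3$, the $i$-th pieces are identical before substitution, unless $o_i=x$ and
$\hat q_i\neq q_i$ for one of the two paths. Let $D_i$ be the distance from $x$ to the copy of $\ell_i$ in
$X_{v_i}$. The argument for \eqref{cross}, applied to a geodesic from $x$ to $\ell_{i+1}$, gives
\[
 D_i\lesssim d(x,q_i)\lesssim D_{i+1}\qquad(i<n),
\]
with constants independent of $K$. If $o_i=x$ and $\hat q_i\neq q_i$, then $|h(q_i)-h(x)|>KD_i$. For large $K$,
this forces $D_{i+1}\geq2D_i$. By Lemma~\ref{doubling} and Remark~\ref{substrem}, the paths are almost
synchronous. Lemma~\ref{sync} now gives a bicombing of $X$.

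\medskip\noindent{\bf The bicombing is tame.}
Let $g$ be isolated in $G$. If $g$ is loxodromic, we argue as in Proposition~\ref{twistprop}. A subpath with
large projection to the axis passes close to a point $q_i$ that is determined by three consecutive edges of
the axis. So it passes close to a fixed orbit of $\langle g\rangle$.

If $g$ is elliptic, let $Z$ be the subtree of points fixed by nontrivial powers of $g$. The cyclic commensurator
of $\langle g\rangle$ is transitive on the edges of $Z$, with nontrivial stabilizers, so $Z$ is finite. After
passing to a power, we may assume that $g$ fixes $Z$. For $v\in Z$, the element $g$ is isolated in $G_v$. So it
has a contracting orbit $\ell_v\subset X_v$, with retraction $\pi_v$. These orbits, and the lines of the edges of
$Z$, are all close to one orbit $\ell$. For an edge $f\notin Z$ at $v$, the set $\pi_v(\ell_f)$ is uniformly bounded.
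We extend $\pi_v$ by a constant beyond $f$, and we obtain a Lipschitz retraction $\pi\colon X\to\ell$.

Let $\alpha$ be a subpath of a combing path that avoids a large neighborhood of $\ell$. It crosses no edge of $Z$.
So $\pi(\alpha)$ is bounded, or it is Hausdorff close to $\pi_v(\alpha\cap X_v)$ for a single $v\in Z$. The set
$\alpha\cap X_v$ is obtained from a subpath $\alpha'$ of a combing path of $X_v$ by deleting marked arcs along lines
$\ell_f$ with $f\notin Z$. If $\pi_v(\alpha')$ were large, then $\alpha'$ would follow $\ell_v$ for a long time. Each
deleted arc has bounded projection, so $\alpha$ itself would come close to $\ell$. This contradiction shows that
$\ell$ is contracting.
\end{proof}

\section{Proof of the main result}\label{final}

\begin{proof}[Proof of Theorem~\ref{technical}]
Let $G=H\rtimes\Z$ be a polynomial mapping torus. We use induction on the rank of $H$. If $G$ is of twist type,
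which includes the case $H=1$, then Proposition~\ref{twistprop} applies.

Otherwise, by Proposition~\ref{dichotomy}, $G$ acts without a fixed point on a one-sided tree. The group $H$ acts
with finite quotient and trivial edge stabilizers. It fixes no vertex, since such a vertex would be unique and hence
fixed by $G$. So every $H_v$ is a proper free factor of $H$, and it has smaller rank by Grushko's theorem. Each $G_v$
is a polynomial mapping torus, so it has a tame bicombing by induction. Proposition~\ref{cyclicprop} gives a tame
bicombing of $G$.
\end{proof}

\begin{thebibliography}{BGGH25}

\bibitem[AB95]{AB} J.~M. Alonso and M.~R. Bridson.
Semihyperbolic groups. {\em Proc. London Math. Soc.} 70 (1995), 56--114.

\bibitem[AM22]{AM} N.~Andrew and A.~Martino.
Free-by-cyclic groups, automorphisms and actions on nearly canonical trees.
{\em J. Algebra} 604 (2022).

\bibitem[BH92]{BH} M.~Bestvina and M.~Handel.
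Train tracks and automorphisms of free groups. {\em Ann. of Math.} 135 (1992), 1--51.

\bibitem[BGGH25]{BGGH} E.~Bongiovanni, P.~Ghosh, F.~G\"ultepe, and M.~Hagen.
Characterizing hierarchically hyperbolic free by cyclic groups. arXiv:2508.15738.

\bibitem[Bow98]{Bow} B.~H. Bowditch.
Cut points and canonical splittings of hyperbolic groups. {\em Acta Math.} 180 (1998), 145--186.

\bibitem[BG10]{BG} M.~R. Bridson and D.~Groves.
The quadratic isoperimetric inequality for mapping tori of free group automorphisms.
{\em Mem. Amer. Math. Soc.} 203 (2010).

\bibitem[Bri03]{Bri} P.~Brinkmann.
Dynamics of free group automorphisms. arXiv:math/0308199.

\bibitem[DK23]{DK} F.~Dahmani and S.~Krishna M~S.
Relative hyperbolicity of hyperbolic-by-cyclic groups.
{\em Groups Geom. Dyn.} 17 (2023). arXiv:2006.07288.

\bibitem[FM15]{FM} S.~Francaviglia and A.~Martino.
Stretching factors, metrics and train tracks for free products. {\em Illinois J. Math.} 59 (2015).

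\bibitem[Ger94]{Ger} S.~M. Gersten.
The automorphism group of a free group is not a ${\rm CAT}(0)$ group.
{\em Proc. Amer. Math. Soc.} 121 (1994), 999--1002.

\bibitem[GL11]{GL} V.~Guirardel and G.~Levitt.
Trees of cylinders and canonical splittings. {\em Geom. Topol.} 15 (2011).

\bibitem[Hru10]{Hr} G.~C. Hruska.
Relative hyperbolicity and relative quasiconvexity for countable groups.
{\em Algebr. Geom. Topol.} 10 (2010).

\bibitem[Lev05]{Lev} G.~Levitt.
Automorphisms of hyperbolic groups and graphs of groups. {\em Geom. Dedicata} 114 (2005), 49--70.

\bibitem[Lin25]{Lin} M.~Linton.
The geometry of subgroups of mapping tori of free groups. arXiv:2510.03145.

\bibitem[Mac00]{Mac} N.~Macura.
Quadratic isoperimetric inequality for mapping tori of polynomially growing automorphisms of free groups.
{\em Geom. Funct. Anal.} 10 (2000).

\bibitem[MP24]{MP} Z.~Munro and H.~Petyt.
Coarse obstructions to cocompact cubulation. arXiv:2407.09275.

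\bibitem[NS92]{NS} W.~D. Neumann and M.~Shapiro.
Equivalent automatic structures and their boundaries. {\em Internat. J. Algebra Comput.} 2 (1992).

\bibitem[Osi06]{Os} D.~V. Osin.
Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems.
{\em Mem. Amer. Math. Soc.} 179 (2006).

\bibitem[Reb01]{Reb} D.~Y. Rebbechi.
{\em Algorithmic properties of relatively hyperbolic groups.} Thesis, 2001. arXiv:math/0302245.

\bibitem[Sis18]{Sis} A.~Sisto.
Contracting elements and random walks. {\em J. Reine Angew. Math.} 742 (2018).

\bibitem[Sun23]{Sun} Q.~Sun.
Quadratic isoperimetric inequality for mapping tori of hyperbolic groups. arXiv:2312.08954.

\end{thebibliography}
\end{document}
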